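\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem*{bigtheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\p}{\mathfrak p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cU}{\mathcal U}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Drig}{\mathbf D_{\mathrm{rig}}}

\title[Partial classicality in arbitrary finite slope]{Classicality and partial classicality of Hilbert modular forms of arbitrary finite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

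\begin{document}

\begin{abstract}
We show that an overconvergent Hilbert eigenform of finite slope and cohomological weight continues analytically in every direction in which its Galois representation is de Rham. We prove the converse in the directions of weight at least $3$. The slope is not bounded, and $p$ may ramify.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An overconvergent $U_p$-eigenform of weight $k$ on a modular curve is classical as soon as its slope is less than $k-1$. This theorem of Coleman \cite{Co} was reproved by Buzzard \cite{Bu} and Kassaei \cite{Ka} through analytic continuation. The equation $U_pf=a_pf$ extends $f$ to the complement of the \'etale ordinary locus, and the bound on the slope serves to cross that locus.

Let $F$ be a totally real field of degree $d\ge2$, and let $\Sigma=\coprod_{\p\mid p}\Sigma_\p$ be its set of $p$-adic embeddings. Write $e_\p$ and $f_\p$ for the ramification index and the residue degree, and normalize $v(p)=1$. Let $f$ be an overconvergent Hilbert form of weight $(k_\sigma)$ with $U_\p f=a_\p f$. After work of Sasaki \cite{Sa}, Tian \cite{Ti} and Pilloni--Stroh \cite{PS1}, Bijakowski \cite{Bi} proved for every $p$ that $f$ is classical if $e_\p(v(a_\p)+f_\p)<k_\sigma$ for all $\p$ and all $\sigma\in\Sigma_\p$. The condition was weakened to
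\begin{equation}\label{slope}
e_\p\,v(a_\p)<k_\sigma-1
\end{equation}
by Tian--Xiao \cite{TX} for $p$ unramified, and by Boxer--Pilloni \cite{BP} for every $p$, in both cases for cusp forms. Past this bound one turns, following Kisin \cite{Ki}, to the Galois representation $\rho_f$. Extending the method of Pan \cite{Pa}, Jiang \cite{J1,J2} recently proved, under an irreducibility hypothesis, that an eigensystem in the completed cohomology of the Hilbert variety is classical if it is de Rham with regular weights.

These results concern forms which extend to the whole variety. A Hilbert eigenform may also extend in some directions and not in others. For $I\subset\Sigma$, Breuil \cite{Br} introduced $I$-classical forms for this reason. For $p$ unramified, Hsu \cite{Hs} showed that $f$ is $I$-classical if $v(a_\p)+f_\p<k_\sigma$ for all $\p$ and all $\sigma\in I\cap\Sigma_\p$. She asked whether $I$-classical eigenforms are de Rham at the embeddings in $I$, and conversely. Families of partially classical forms are studied in \cite{DH}, and a representation-theoretic analogue in \cite{Di,Wu}.

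We attach to each $\sigma\in\Sigma$ a closed subset $Z_\sigma$ of the Hilbert variety $X$, which plays the role of the \'etale ordinary locus. Every form of finite slope extends to $X\setminus\bigcup_\sigma Z_\sigma$. We call it \emph{$I$-classical} if it extends to $X\setminus\bigcup_{\sigma\notin I}Z_\sigma$, so that $\Sigma$-classical means classical.

\begin{bigtheo}
Let $p$ be any prime. Let $f$ be an overconvergent Hilbert eigenform of finite slope, of Iwahori level at $p$, and of weight $(k_\sigma)$, the $k_\sigma\ge2$ having the same parity. Let $I\subset\Sigma$.
\begin{enumerate}
\item If $\rho_f$ is $\sigma$-de Rham for every $\sigma\in I$, then $f$ is $I$-classical.
\item If $f$ is $I$-classical, then $\rho_f$ is $\sigma$-de Rham for every $\sigma\in I\cap\Sigma_\p$ such that $k_\sigma\ge3$ or $F_\p=\Q_p$.
\end{enumerate}
\end{bigtheo}

Thus, if all $k_\sigma\ge3$ or if $p$ splits completely, the sets $Z_\sigma$ that $f$ fails to cross are exactly those for which $\rho_f$ is not $\sigma$-de Rham. We do not prove (2) in the remaining case, where $k_\sigma=2$ and $F_\p\ne\Q_p$. Nothing is assumed about the image of $\rho_f$, its reduction, or its Frobenius eigenvalues.

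For $p$ unramified our domains contain those of Hsu (Remark \ref{hsu}), so (1) answers the second of her questions for these forms. The inequality \eqref{slope} at $\sigma$ implies that $\rho_f$ is $\sigma$-de Rham. We also record that \eqref{slope} for $\sigma\in I$ gives $I$-classicality for forms which are only eigenvectors of the $U_\p$ (Corollary \ref{small}). This last statement contains the theorem of \cite{Bi}, and is a short consequence of the slope bounds of \cite{BP}. For $I=\Sigma$ and $\rho_f$ irreducible, part (1) is essentially a case of Jiang's theorem, which we do not use.

The obstruction to crossing $Z_\sigma$ lies in one of the higher Coleman theories of \cite{BP}. Near a point with a single crystalline period, we factor the $\sigma$-weight on the eigenvariety as $h_\sigma=n_\sigma u_\sigma$ up to a unit, where $n_\sigma$ measures the failure to be de Rham and $u_\sigma$ kills the obstruction. Flatness over weight space then gives (1). This factorization is the rank two equation of the local model of Breuil--Hellmann--Schraen \cite{BHS}; see also \cite{Be}. The use of torsion-free families of interior cohomology comes from \cite{BP}. For (2) we approximate $f$ by classical forms with the same weight at $\sigma$, using a Kawamata--Viehweg theorem with uniformly bounded $p$-torsion.

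The text is arranged as follows. Part \ref{var} defines the sets $Z_\sigma$. Part \ref{hecke} identifies the obstructions and studies the families of Galois representations. Assertion (1) is proved in Part \ref{class}, and assertion (2) in Part \ref{conv}.

\section{The Hilbert variety and its modular forms}\label{var}

\subsection{Modular forms}

Let $L$ be a finite extension of $\Q_p$, which we enlarge whenever needed, and identify $\Sigma$ with $\mathrm{Hom}(F,L)$. Fix uniformizers $\varpi_\p$ of the rings $O_\p=O_{F_\p}$, and an ideal $\mathfrak n$ prime to $p$. Let $X$ be a smooth projective toroidal compactification of the Shimura variety of $\mathrm{GL}_{2/F}$ of level $K_1(\mathfrak n)\cap K_0(\prod\p)$, seen as an adic space over $L$. Let $D$ be its boundary. If the level is not neat, we pass to a neat normal subgroup and take invariants.

A \emph{weight} is a family of integers $\kappa=((k_\tau)_{\tau\in\Sigma},w)$ with $k_\tau\equiv w\pmod 2$. In terms of the Hilbert--Blumenthal abelian scheme $A$, the associated line bundle is
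\[
\omega^\kappa=\bigotimes_\tau\omega_{A,\tau}^{k_\tau}\otimes\bigl(\wedge^2\mathcal H^1_{\mathrm{dR}}(A)_\tau\bigr)^{(w-k_\tau)/2}.
\]
A classical form is a section of $\omega^\kappa$ on $X$. An overconvergent form is a section on a strict neighbourhood of the multiplicative ordinary locus.

Let $U_\p^{\mathrm{cl}}$ be the usual Hecke operator at $\p$, which includes the factor $N\p^{-1}$. Put
\[
U_\p=U_\p^{\mathrm{cl}}\prod_{\tau\in\Sigma_\p}\tau(\varpi_\p)^{(k_\tau-w)/2},\qquad U_p=\prod_\p U_\p^{e_\p}.
\]
Let $\mathbb T$ be the algebra generated by the $U_\p$, the $U_{\mathfrak l}$ for $\mathfrak l\mid\mathfrak n$, and the $T_{\mathfrak l},S_{\mathfrak l}$ for $\mathfrak l\nmid p\mathfrak n$. An \emph{eigenform} is an eigenvector for $\mathbb T$. A form has \emph{finite slope} if it is killed by $Q(U_p)$ for a polynomial $Q$ with $Q(0)\ne0$.

\begin{rema}
Slopes are normalized as in \cite{Bi}. That paper works on the moduli space of polarized abelian schemes, with forms invariant under the totally positive units. Our forms are the invariants for this action twisted by $\prod_\tau\tau^{(w-k_\tau)/2}$. The untwisted action, which is the one written in \cite{Bi}, has non-zero invariants only in parallel weight.
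\end{rema}

Two standard facts will be used, for weights with all $k_\tau\ge2$.
\begin{itemize}
\item[(Q)] An overconvergent form is determined by its non-constant Fourier coefficients. This follows from the irreducibility of the Igusa tower; see \cite{AG}. In particular an eigenform is determined up to a scalar by its eigenvalues.
\item[(E)] The Eisenstein series map onto the space $H^0(D,\omega^\kappa)$ of constant terms, even in weight $2$ since $d\ge2$. The eigensystems in $H^0(D,\omega^\kappa)$ and in $H^1(X,\omega^\kappa)$ have reducible Galois representations. See \cite{Fr,Ha}.
\end{itemize}

An eigenform $f$ of finite slope has a semisimple representation $\rho_f:G_F\to\mathrm{GL}_2(L)$, whose trace on a geometric Frobenius at $\mathfrak l$ is the eigenvalue of $T_{\mathfrak l}$. It comes from Proposition \ref{fam} if $f$ is cuspidal, and from (E) otherwise. For $\sigma\in\Sigma_\p$, we say that $\rho_f$ is \emph{$\sigma$-de Rham} if $\mathbf D_{\mathrm{dR}}(\rho_f|G_{F_\p})\otimes_{F_\p\otimes L,\sigma}L$ has dimension $2$. Irreducible will mean absolutely irreducible.

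\subsection{Partially classical forms}

Let $X_\infty\to X$ be the variety of infinite level at $p$. Over it, $T_pA$ has a basis $(\mathbf e_1,\mathbf e_2)$ over $O_F\otimes\mathbb Z_p$, and $\mathbf e_1$ generates the Iwahori level structure $H$. The Hodge--Tate period map $X_\infty\to\prod_\tau\mathbb P^1$ of \cite{S2,PS2,BP} has coordinates
\[
z_\tau=\HT_\tau(\mathbf e_2)/\HT_\tau(\mathbf e_1).
\]
The images in $X$ of the sets $\{|z_\tau|\ge R\text{ for all }\tau\}$ form a basis of strict neighbourhoods of the multiplicative ordinary locus. On the boundary, $(z_\tau)_{\tau\in\Sigma_\p}$ comes from a point of $\mathbb P^1(F_\p)$. The branches of the correspondence $U_\p$ act by
\begin{equation}\label{dyn}
z_\tau\longmapsto (z_\tau+\tau(b))/\tau(\varpi_\p)\qquad(\tau\in\Sigma_\p,\ b\in O_\p),
\end{equation}
and fix the other coordinates. The Iwahori subgroup preserves the compact set $\tau(O_\p)\subset\mathbb P^1$ and the open residue disc of $\infty$.

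\begin{defi}
For $\tau\in\Sigma_\p$, let $Z_\tau\subset X$ be the closed set where $z_\tau\in\tau(O_\p)$. For $I\subset\Sigma$ put $\Omega_I=X\setminus\bigcup_{\tau\notin I}Z_\tau$. An overconvergent form is \emph{$I$-classical} if it extends to a section of $\omega^\kappa$ on $\Omega_I$.
\end{defi}

Let $Y_I\subset\Omega_I$ be the open set where $z_\tau$ lies in the open residue disc of $\infty$ for all $\tau\notin I$. Both sets are stable under the Hecke correspondences, and $Y_I\cap Y_J=Y_{I\cap J}$. In indices we write $\sigma$ for $\{\sigma\}$.

\begin{lemm}\label{auto}
An overconvergent form of finite slope extends uniquely to a section of finite slope on $\Omega_\emptyset$. A section of finite slope on $Y_I$ extends uniquely to one on $\Omega_I$.
\end{lemm}

\begin{proof}
On a quasi-compact open $W\subset\Omega_I$, the distance from $z_\tau$ to $\tau(O_\p)$ is bounded below for $\tau\notin I$. By \eqref{dyn}, these $z_\tau$ tend uniformly to $\infty$ on $U_p^j(W)$. If $Q(U_p)f=0$ and $Q(0)\neq0$, then $f=U_p^jf_j$ for a unique $f_j$ killed by $Q(U_p)$. For large $j$ this formula defines $f$ on $W$.
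\end{proof}

\begin{rema}\label{hsu}
Suppose that $p$ is unramified. In \cite{Hs}, a form is called $I$-classical if it extends to a strict neighbourhood of $\{\deg_\tau H=1\text{ for all }\tau\notin I\}$. The open set $\Omega_I$ is such a neighbourhood. Since $Z_\tau$ is closed and stable under generization, it suffices to see that $\deg_\tau H=1$ is impossible on $Z_\tau$.

If $\deg_\tau H=1$, the Raynaud scheme $G=A[\p]/H[\p]$ has $\deg_\tau G=0$. So $\omega_{G^D,\tau}$ is free of rank one modulo $p$, and $\HT_\tau$ sends a point of $G$ to its Raynaud coordinate of index $\tau$, up to a unit. By Raynaud's equations, at a non-zero point this coordinate has valuation at most $(p+\dots+p^{f_\p-1})/(p^{f_\p}-1)<1$. Hence $\HT_\tau(\mathbf e_2-b\,\mathbf e_1)\ne0$ for all $b\in O_\p$.

Our notion therefore implies that of \cite{Hs}. Assertion (2) of the theorem refers to ours.
\end{rema}

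\section{Hecke operators and families}\label{hecke}

\subsection{Higher Coleman theory}

For $J\subset\Sigma$, consider the cohomology of $\omega^\kappa$ on $Y_J$ with support in $Y_J\setminus\bigcup_{J'\subsetneq J}Y_{J'}$. By \cite{BP} it has slope decompositions for $U_p$. Let $R\Gamma_J(\kappa)$ be its finite slope part, with cohomology groups $H^i_J(\kappa)$. Define $R\Gamma_J(\kappa,\cusp)$ and $H^i_J(\kappa,\cusp)$ likewise with $\omega^\kappa(-D)$. Let $\overline H_J(\kappa)$ be the image of $H^{|J|}_J(\kappa,\cusp)$ in $H^{|J|}_J(\kappa)$.

These are the groups attached in \cite{BP} to the sign $+$ and to the Weyl element which is non-trivial exactly at $J$. Finite slope parts do not depend on the depth of the $K_0$-level at $p$. The results we need are summarized in \cite[\S\S1.2--1.4]{BP} and proved in \cite[\S\S5--6]{BP}.

\begin{theo}[Boxer--Pilloni]\label{BP}
Let $\kappa$ be a weight.
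\begin{enumerate}
\item[(a)] $H^0_\emptyset(\kappa)$ and $H^0_\emptyset(\kappa,\cusp)$ are the spaces of overconvergent forms and cusp forms of finite slope. One has $H^i_J(\kappa)=0$ for $i<|J|$, and $H^i_J(\kappa,\cusp)=0$ for $i>|J|$.
\item[(b)] There is a Hecke-equivariant spectral sequence
\[
E_1^{i,j}=\bigoplus_{|J|=i}H^{i+j}_J(\kappa)\Longrightarrow H^{i+j}(X,\omega^\kappa),
\]
and a compatible one for cuspidal cohomology.
\item[(c)] The slopes of $U_\p$ on $\overline H_J(\kappa)$ are at least $e_\p^{-1}\sum_{\tau\in J\cap\Sigma_\p}(k_\tau-1)$. On $H^i_J(\kappa)$ and $H^i_J(\kappa,\cusp)$ the same bound holds up to an additive constant independent of $\kappa$.
\item[(d)] Let $b\in\Q$. Let $\cU=\operatorname{Sp}\Lambda$ be a small enough polydisc centred at $0$, with coordinates $(h_\tau)_{\tau\in\Sigma}$. There is a Hecke-equivariant map $C_{J,\cusp}\to C_J$ of perfect complexes of $\Lambda$-modules with the following property. Let $\lambda=((\lambda_\tau),w)$ be a weight with all $\lambda_\tau-k_\tau$ sufficiently divisible. Then the fibre at $h_\tau=\lambda_\tau-k_\tau$ is the part of slope $\le b$ of $R\Gamma_J(\lambda,\cusp)\to R\Gamma_J(\lambda)$. Here the operators at $p$ which are interpolated, and which define the slope, are
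\[
U_{\p,J}=U_\p\prod_{\tau\in J\cap\Sigma_\p}\tau(\varpi_\p)^{1-\lambda_\tau}.
\]
\end{enumerate}
\end{theo}

We call the weights $\lambda$ in (d) the \emph{integral points} of $\cU$; the centre is $\kappa$. From now on, $k_\tau\ge2$ for all $\tau$.

\subsection{Obstructions to continuation}

The long exact sequence of the pair $(Y_\sigma,Y_\emptyset)$ gives a Hecke-equivariant map
\[
c_\sigma:H^0_\emptyset(\kappa)\longrightarrow H^1_\sigma(\kappa).
\]
It sends cusp forms into $\overline H_\sigma(\kappa)$.

\begin{prop}\label{crit}
A form $f$ of finite slope is $I$-classical if and only if $c_\sigma(f)=0$ for all $\sigma\in I$. It then has a unique extension of finite slope to $\Omega_I$.
\end{prop}

\begin{proof}
Let $g$ be an extension of $f$ to $\Omega_I$. By \eqref{dyn}, $U_p^jg=U_p^jf$ on $Y_\emptyset$ for large $j$. So $U_p^jc_\sigma(f)=0$ for $\sigma\in I$, and $c_\sigma(f)=0$.

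Conversely, let $Q(U_p)f=0$ with $Q(0)\ne0$. Then $Q(U_p)$ is bijective on every group of cohomology with support whose finite slope part is zero. We show by induction on $J\subset I$ that $f$ has a unique extension $f_J$ to $Y_J$ killed by $Q(U_p)$.

Let $J\neq\emptyset$. The $f_{J'}$ for $J'\subsetneq J$ glue to a section on $\bigcup Y_{J'}$. The obstruction to extending it to $Y_J$ is killed by $Q(U_p)$, so it lies in $H^1_J(\kappa)$. It vanishes by hypothesis if $|J|=1$, and by Theorem \ref{BP}(a) if $|J|\ge2$. Since $H^0_J(\kappa)=0$, exactly one extension is killed by $Q(U_p)$. Lemma \ref{auto} concludes the proof.
\end{proof}

\begin{coro}\label{small}
Let $f$ be an overconvergent form which is a generalized eigenvector of the $U_\p$, with non-zero eigenvalues $a_\p$. If $e_\p v(a_\p)<k_\sigma-1$ for all $\p$ and all $\sigma\in I\cap\Sigma_\p$, then $f$ is $I$-classical.
\end{coro}

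\begin{proof}
By (E), we may subtract an Eisenstein series in the same generalized eigenspace and assume that $f$ is cuspidal. Then $c_\sigma(f)\in\overline H_\sigma(\kappa)$ vanishes for $\sigma\in I$ by Theorem \ref{BP}(c).
\end{proof}

\subsection{Families of Galois representations}\label{families}

Let $f$ be a cuspidal eigenform of finite slope and weight $\kappa$, with eigensystem $x$. Apply Theorem \ref{BP}(d) for all $J$, with $b$ larger than the slope of $f$. We shall shrink $\cU$ without further comment.

Choose $\theta\in\mathbb T$ with $\theta(x)=0$, and with $|\theta|>1$ at the finitely many other eigensystems in the central fibres. Replace the complexes by their direct summands supported at $x$. The \emph{$x$-part} of a Hecke module is the sum of the generalized eigenspaces on which $v(U_p)\le b$ and $|\theta|<1$. If $\lambda$ is integral and $\lambda_\tau=k_\tau$ for $\tau\in J$, the fibre of $C_J$ at $\lambda$ is now the $x$-part of $R\Gamma_J(\lambda)$, and similarly for $C_{J,\cusp}$.

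Let $M_J$ be the image of $H^{|J|}(C_{J,\cusp})$ in $H^{|J|}(C_J)$, and let $M_J(\lambda)$ be its fibre at $\lambda$. Let $T_J\subset\mathrm{End}_\Lambda(M_J)$ be the $\Lambda$-algebra generated by the $T_{\mathfrak l}$, $S_{\mathfrak l}$ and $U_{\p,J}$. If $M_J\ne0$, it has a single point above $\kappa$, again denoted by $x$. Put $M=M_\emptyset$ and $T=T_\emptyset$. Thus $M(\kappa)$ is the generalized eigenspace of $f$ in the space of cusp forms.

For $\p\mid p$, let $\delta_J:F_\p^\times\to T_J^\times$ be the character with $\delta_J(\varpi_\p)=U_{\p,J}$ whose restriction to $O_\p^\times$ takes values in $\Lambda^\times$ and interpolates
\[
\prod_{\tau\in\Sigma_\p}\tau^{(\lambda_\tau-w)/2}\prod_{\tau\in J\cap\Sigma_\p}\tau^{1-\lambda_\tau}.
\]
For $(\varphi,\Gamma)$-modules over the Robba ring $\mathcal R$ we follow \cite{KPX}. The Sen operator of the cyclotomic character is $+1$.

\begin{prop}\label{fam}
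\begin{enumerate}
\item The module $M_J$ is torsion-free. If $\lambda$ is integral and $\lambda_\tau=k_\tau$ for $\tau\in J$, then $M_J(\lambda)$ surjects onto the $x$-part of $\overline H_J(\lambda)$.
\item If $J=\emptyset$ or $J=\{\sigma\}\subsetneq\Sigma_\p$, then $M_J$ is free and this surjection is bijective. In the second case $H^1_\sigma(\lambda,\cusp)=H^1_\sigma(\lambda)$.
\item The ring $T_J$ is reduced. It carries a two-dimensional pseudocharacter of $G_F$ with Frobenius traces $T_{\mathfrak l}$. At a Zariski dense set of points $y$, this is the trace of the representation $\rho_y$ of a classical cusp form, and $H^0(\Drig(\rho_y|G_{F_\p})(\delta_{J,y}^{-1}))\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{BP}(a) at $\kappa$, we can represent $C_J$ by free modules in degrees $\ge|J|$, and $C_{J,\cusp}$ by free modules in degrees $\le|J|$. So $H^{|J|}(C_J)$ is torsion-free, and $H^{|J|}(C_{J,\cusp})$ commutes with base change. This gives (1), and (2) for $J=\emptyset$.

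If $\{\sigma\}\subsetneq\Sigma_\p$, then $Y_\sigma\setminus Y_\emptyset$ misses the boundary, because there $|z_\tau|$ is independent of $\tau\in\Sigma_\p$. The two complexes then agree, so they reduce to one free module in degree $1$. This proves (2).

Take $\lambda$ integral with $\lambda_\tau\ll0$ for $\tau\in J$ and $\lambda_\tau\gg0$ for $\tau\notin J$. Take it also in the Zariski open set where the formation of $M_J$ commutes with base change. By Theorem \ref{BP}(b,c), $M_J(\lambda)$ lies in classical interior cohomology, which in such a weight comes from cusp forms. The algebra $T_J$ acts semisimply on it, since the two refinements at each $\p$ have different slopes. These $\lambda$ are Zariski dense and $M_J$ is torsion-free. Hence $T_J$ is reduced, and the points $y$ above these $\lambda$ are Zariski dense.

The pseudocharacter is obtained by interpolation \cite[\S7]{Ch}. By local-global compatibility \cite{Sk}, the eigenvalue of $U_\p^{\mathrm{cl}}$ at $y$ is an eigenvalue of $\varphi^{f_\p}$ on $\mathbf D_{\mathrm{cris}}(\rho_y|G_{F_\p})$, and the Hodge filtration at $\tau$ jumps at $(w-\lambda_\tau)/2$ and $(w+\lambda_\tau)/2-1$. The character $\delta_{J,y}$ has this Frobenius eigenvalue and the smaller jump at every $\tau$. This gives the last assertion.
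\end{proof}

\subsection{The weight and the de Rham condition}\label{local}

Assume that $\rho_f$ is irreducible, and fix $\p$. The pseudocharacter of each non-zero $T_J$ is then the trace of a representation $\rho_J$ on $T_J^2$, irreducible at every point. Put
\[
\Delta_J=\Drig(\rho_J|G_{F_\p})(\delta_J^{-1}),\qquad\Delta=\Delta_\emptyset,\qquad m_\tau=k_\tau-1\ge1.
\]
Let $t_\tau\in\mathcal R$ be the factor of Fontaine's $t$ such that $\mathcal R(\tau)\simeq t_\tau\mathcal R$. Let $B$ be a quotient of both $T$ and $T_J$ lying over $\kappa$, compatibly with the Hecke operators. By Carayol's theorem $\rho_\emptyset\otimes B\simeq\rho_J\otimes B$. Therefore
\begin{equation}\label{sub}
\Delta_J\otimes B\simeq\prod_{\tau\in J\cap\Sigma_\p}t_\tau^{m_\tau}\cdot(\Delta\otimes B).
\end{equation}

The cohomology of $\Delta_J$ is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[\S4.4]{KPX}. Choose it minimal at $x$. It begins with $T_J^{r}\xrightarrow{\partial}T_J^{r'}$, where $r=\dim H^0(\Delta_{J,x})\le2$. By Proposition \ref{fam}(3), $\partial$ has a non-zero kernel at a dense set of points. As $T_J$ is reduced, we obtain:
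\begin{equation}\label{period}
\text{if $M_J\ne0$ then $r\ge1$, and if $r=1$ then $\partial=0$.}
\end{equation}
From now on $r$ and $\partial$ refer to $J=\emptyset$. There is a map $\iota:T^r\to\Delta$ which identifies $\ker(\partial\otimes B)$ with $H^0(\Delta\otimes B)$ for every quotient $B$ of $T$.

Let $\sigma\in\Sigma_\p$. Localize $\Delta$ at $\zeta_{p^j}-1$ for a large $j$, and take the component given by an embedding $F_\p(\zeta_{p^j})\to L$ extending $\sigma$. We get a free $T[[t]]$-module $\Delta^+_\sigma$ of rank two, with a derivation $\nabla$ such that $\nabla t=t$. By density of classical points, the characteristic polynomial of $\nabla$ modulo $t$ has roots $0$ and $-m_\sigma-h_\sigma$. So the eigenvalues of $\nabla$ on $\Delta^+_\sigma/t^{m_\sigma+1}$ are $i$ and $i-m_\sigma-h_\sigma$, for $0\le i\le m_\sigma$.

Let $W_\sigma$ be the direct summand corresponding to the two eigenvalues $0$ and $-h_\sigma$ that vanish at $x$. It is free of rank two over $T$. The kernel of $W_\sigma\to\Delta^+_\sigma/t$ is a direct summand $T\xi_\sigma$, and $\xi_\sigma$ is divisible by $t^{m_\sigma}$. For any basis $(\xi_\sigma,\eta_\sigma)$ of $W_\sigma$ we have
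\[
\nabla\xi_\sigma=-h_\sigma\xi_\sigma,\qquad\nabla\eta_\sigma=n_\sigma\xi_\sigma\qquad\text{with }n_\sigma\in T.
\]
Let $y$ be a point of integral weight with $h_\sigma(y)=0$. The horizontal vectors of $\Delta^+_{\sigma,y}[1/t]$ are identified with those of $W_{\sigma,y}$. Hence
\begin{equation}\label{dR}
\rho_y\text{ is $\sigma$-de Rham}\iff n_\sigma(y)=0 .
\end{equation}

Let $\iota_\sigma:T^r\to W_\sigma$ be the composite of $\iota$ with the localization and the projection. It sends $\ker(\partial\otimes B)$ to horizontal vectors. It is injective at $x$, because crystalline periods inject into de Rham periods.

\begin{lemm}\label{relation}
\begin{enumerate}
\item Suppose that $r=1$, and write $\iota_\sigma(1)=u_\sigma\eta_\sigma+u'_\sigma\xi_\sigma$. Then $u_\sigma$ and $u'_\sigma$ do not both vanish at $x$, and $u_\sigma n_\sigma=u'_\sigma h_\sigma$.
\item Suppose that $r=2$. Then $\rho_f$ is crystalline at $\p$, and $2e_\p v(a_\p)=\sum_{\tau\in\Sigma_\p}m_\tau$. There is $\tau\in\Sigma_\p\setminus\{\sigma\}$ such that $M_{\{\sigma,\tau\}}=0$ and, for suitable $\eta_\sigma$ and $\eta_\tau$,
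\[
h_\sigma h_\tau=n_\sigma n_\tau .
\]
\end{enumerate}
\end{lemm}

\begin{proof}
In case (1), $\partial=0$ by \eqref{period}, and the relation says that $\nabla\iota_\sigma(1)=0$.

In case (2), $\Delta_x$ is crystalline and $\varphi^{f_\p}$ acts on its periods by a scalar. The same holds for $\rho_f|G_{F_\p}$, and weak admissibility gives the slope. Each $\iota_\tau$ is an isomorphism, and we use it to identify $W_\tau$ with $T^2$. Then $\xi_\tau(x)$ spans the Hodge line at $\tau$. Every line in $H^0(\Delta_x)$ defines a $\varphi$-stable submodule, so by weak admissibility the Hodge lines are not all equal.

Choose $\tau$ such that $(\xi_\sigma,\xi_\tau)$ is a basis. If $M_{\{\sigma,\tau\}}\ne0$, then \eqref{sub} and \eqref{period} give a non-zero vector lying in both Hodge lines, which is impossible. Now take $\eta_\sigma=\xi_\tau$ and $\eta_\tau=\xi_\sigma$. At a dense set of points, $\ker\partial$ contains a non-zero vector $\alpha\xi_\sigma+\beta\xi_\tau$. It satisfies $\alpha h_\sigma=\beta n_\sigma$ and $\alpha n_\tau=\beta h_\tau$. So $h_\sigma h_\tau-n_\sigma n_\tau$ vanishes at these points, hence in $T$.
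\end{proof}

\begin{rema}\label{ding}
If $\rho_f$ is not $\sigma$-de Rham, then $r=1$ and $u_\sigma(x)=0$. The crystalline period thus lies in the Hodge line at $\sigma$. Its Newton number is at least its Hodge number, so $e_\p v(a_\p)\ge k_\sigma-1$. This recovers a result of Ding \cite[Appendix A]{Di}.
\end{rema}

\section{Classicality of overconvergent forms}\label{class}

We now prove the first half of the main theorem.

\begin{theo}\label{main}
Let $f$ be an eigenform of finite slope and weight $\kappa$, with all $k_\tau\ge2$. If $\rho_f$ is $\sigma$-de Rham for all $\sigma\in I$, then $f$ is $I$-classical.
\end{theo}

Suppose first that $\rho_f$ is irreducible, so that $f$ is cuspidal by (E). Fix $\sigma\in I\cap\Sigma_\p$ and keep the notation of \S\ref{local}. We have $n_\sigma(x)=0$. By Proposition \ref{crit}, we must show that $c_\sigma(f)=0$.

\subsection{The case of one crystalline period}

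Here the argument applies to generalized eigenforms as well.

\begin{prop}\label{one}
Suppose that $r=1$. If $g\in M(\kappa)$ satisfies $n_\sigma g=0$, then $c_\sigma(g)=0$. In particular $c_\sigma(f)=0$.
\end{prop}

\begin{proof}
We may assume that $P=c_\sigma(M(\kappa))$ is non-zero. Let $B\subset\mathrm{End}_L(P)$ be the local algebra generated by the $T_{\mathfrak l}$, $S_{\mathfrak l}$ and the operators at $p$. It is a quotient of $T$. It is also a quotient of $T_\sigma$, since $P$ is a subquotient of $M_\sigma(\kappa)$ by Proposition \ref{fam}(1).

We claim that $u_\sigma=0$ in $B$. By \eqref{sub}, $H^0(\Delta_{\sigma,x})$ embeds in the line $H^0(\Delta_x)$. So \eqref{period}, applied to $J=\{\sigma\}$, gives an element of $H^0(\Delta_\sigma\otimes B)$ which is non-zero at $x$. Its image in $H^0(\Delta\otimes B)=B\,\iota(1)$ is a generator, and is divisible by $t_\sigma^{m_\sigma}$. Hence $\iota_\sigma(1)$ lies in $B\xi_\sigma$, which proves the claim.

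In particular $u_\sigma(x)=0$. By Lemma \ref{relation}(1), $u'_\sigma$ is a unit and $h_\sigma=n_\sigma u$, where $u=u_\sigma/u'_\sigma$. Let $M'$ be the quotient of $M$ by the $h_\tau$ with $\tau\ne\sigma$. As $M$ is free over $\Lambda$, the element $h_\sigma$ acts injectively on $M'$. So does its factor $n_\sigma$.

Lift $g$ to $\tilde g\in M'$. Since $n_\sigma g=0$, there is $g'\in M'$ with
\[
n_\sigma\tilde g=h_\sigma g'=n_\sigma ug' .
\]
Thus $\tilde g=ug'$ and $g\in uM(\kappa)$. Finally $c_\sigma(g)\in uP=0$.
\end{proof}

\subsection{The case of two crystalline periods}

\begin{prop}\label{two}
If $r=2$, then $c_\sigma(f)=0$.
\end{prop}

\begin{proof}
Take $\tau$ as in Lemma \ref{relation}(2). By Proposition \ref{fam}(2), the modules $M$, $M_\sigma$ and $M_\tau$ are free. Let $R$, $R_\sigma$ and $R_\tau$ be their ranks.

Let $J$ be a non-empty subset of $\{\sigma,\tau\}$. Call an integral point $\lambda$ \emph{$J$-large} if $\lambda_\upsilon=k_\upsilon$ for $\upsilon\in J$ and $\lambda_\upsilon\gg0$ for $\upsilon\notin J$. These points are Zariski dense in $\{h_\upsilon=0,\ \upsilon\in J\}$. Let $M(\lambda)^{\mathrm{cl}}\subset M(\lambda)$ be the subspace of classical forms. We claim that for $J$-large $\lambda$ there is an exact sequence
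\begin{equation}\label{exact}
0\longrightarrow M(\lambda)^{\mathrm{cl}}\longrightarrow M(\lambda)\longrightarrow\bigoplus_{\upsilon\in J}M_\upsilon(\lambda)\longrightarrow0 .
\end{equation}

Consider the $x$-part of the spectral sequence in weight $\lambda$. By Theorem \ref{BP}(c), only the subsets of $J$ contribute. So $E_1^{1,0}=\bigoplus_{\upsilon\in J}M_\upsilon(\lambda)$, and $E_2^{0,0}$ is the space of classical forms. The differential $E_1^{1,0}\to E_1^{2,0}$ factors through cuspidal cohomology, by Proposition \ref{fam}(2). It therefore lands in the $x$-part of $\overline H_{\{\sigma,\tau\}}(\lambda)$, which is zero. Hence the cokernel of $E_1^{0,0}\to E_1^{1,0}$ embeds in $H^1(X,\omega^\lambda)$. Its eigensystems are irreducible, so it vanishes by (E). By (E) again, $E_1^{0,0}$ is the sum of $M(\lambda)$ and of a space of classical forms. This proves \eqref{exact}.

Suppose that $c_\sigma(f)\ne0$. By (Q), every non-zero $\mathbb T$-submodule of $M(\kappa)$ contains $f$. So $c_\sigma$ embeds $M(\kappa)$ in $M_\sigma(\kappa)$, and $R\le R_\sigma$. On the other hand \eqref{exact} with $J=\{\sigma,\tau\}$ gives $R\ge R_\sigma+R_\tau$. Hence $R=R_\sigma$ and $R_\tau=0$.

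Let $\lambda$ be $\{\tau\}$-large. By \eqref{exact}, all of $M(\lambda)$ is classical. The algebra $T$ acts semisimply on it, since every prime above $p$ has an embedding of large weight. So $n_\tau$ kills $M(\lambda)$, by \eqref{dR}. By density, $n_\tau=h_\tau\phi$ for some $\phi\in\mathrm{End}_\Lambda(M)$. Lemma \ref{relation}(2) now gives $h_\sigma=n_\sigma\phi$.

Let $\lambda$ be $\{\sigma\}$-large. By \eqref{exact}, $M(\lambda)^{\mathrm{cl}}=0$. An eigenform in $M(\lambda)$ has a single crystalline period in the above sense: its slope is bounded while $\lambda_\tau$ is large, so the slope equality of Lemma \ref{relation}(2) fails. If it were $\sigma$-de Rham, Proposition \ref{one} would show that $c_\sigma$ kills it. The other $c_\upsilon$ kill it by Theorem \ref{BP}(c), so it would be classical. Therefore $n_\sigma$ is invertible on $M(\lambda)$.

It follows that $n_\sigma$ is injective on the free $\Lambda/h_\sigma$-module $M/h_\sigma M$. From $n_\sigma\phi=h_\sigma$ we get $\phi=h_\sigma\phi'$ with $\phi'\in\mathrm{End}_\Lambda(M)$, and then $n_\sigma\phi'=1$. This contradicts $n_\sigma(x)=0$.
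\end{proof}

\subsection{End of the proof}

Theorem \ref{main} is now proved when $\rho_f$ is irreducible. The next proposition completes it.

\begin{prop}\label{eis}
If $\rho_f$ is reducible, then $f$ is classical and $\rho_f$ is de Rham.
\end{prop}

\begin{proof}
If $f$ is not cuspidal, (E) provides an Eisenstein eigenform with the same eigenvalues, and we conclude by (Q).

Let $f$ be cuspidal, with $\rho_f=\chi_1\oplus\chi_2$. After a finite cover and a blow-up of $\operatorname{Sp}T$, the pseudocharacter is the trace of a representation on a vector bundle \cite[Lemma 7.8.11]{BC}. Interpolation from the classical points, as in \S\ref{local}, gives two facts. The Sen weights of $\rho_f$ at $\tau$ are integers differing by $k_\tau-1$. For each $\p$, the eigenvalue of $U_\p^{\mathrm{cl}}$ occurs in $\mathbf D_{\mathrm{cris}}(\chi_1|G_{F_\p})$ or in $\mathbf D_{\mathrm{cris}}(\chi_2|G_{F_\p})$.

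So the $\chi_i$ are Hodge--Tate. As $F$ is totally real, they are powers of the cyclotomic character up to finite order, and the weight is parallel, say equal to $k$. After a twist we may take $w=k$. Up to order, the Frobenius values of the $\chi_i$ are then $\psi_1(\mathfrak l)$ and $\psi_2(\mathfrak l)N\mathfrak l^{k-1}$, with $\psi_1,\psi_2$ of finite order.

Let $\mathfrak q\mid p\mathfrak n$ be such that the eigenvalue $a_{\mathfrak q}$ of $U_{\mathfrak q}$ is non-zero. We claim that one of the $\chi_i$ is unramified at $\mathfrak q$, with Frobenius value $a_{\mathfrak q}$. For $\mathfrak q\mid p$ we have just seen this. For $\mathfrak q\mid\mathfrak n$, let $\mu$ be the unramified character of the Weil group sending Frobenius to $U_{\mathfrak q}$. The identity $\mu^2-\mu\operatorname{tr}\rho+\det\rho=0$ holds at the classical eigensystems of $M$, hence at $x$ by density. A group is not the union of two proper subgroups, so $\mu$ specializes to $\chi_1$ or $\chi_2$.

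The Dirichlet series of $f$ is therefore $L(\psi_1,s)L(\psi_2,s-k+1)$ times a finite Dirichlet polynomial. Since $d\ge2$, $k\ge2$ and $\rho_f$ is odd, this is the Dirichlet series of a holomorphic Eisenstein series of some level. By (Q), $f$ is equal to that series.
\end{proof}

\section{A uniform vanishing theorem and the converse}\label{conv}

\subsection{Vanishing up to bounded torsion}

The proof of the next theorem transposes to the pro-\'etale site Raynaud's Frobenius argument in \cite{DI}. For Kodaira vanishing by perfectoid methods, see Bhatt \cite{Bh}.

\begin{theo}\label{KV}
Let $\fX$ be a flat projective $O_L$-scheme whose generic fibre $S$ is smooth of pure dimension $d$. Let $N$ be a nef and big line bundle on $S$, and let $\fF$ be a coherent sheaf on $\fX$ extending $\Omega^d_S\otimes N$. There is an integer $c$ such that
\[
p^cH^i(\fX,\fF\otimes\fM)=0
\]
for all $i>0$ and all line bundles $\fM$ on $\fX$ which are nef on the special fibre.
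\end{theo}

\begin{proof}
\emph{Reduction to the ample case.} Let $g:\fX'\to\fX$ be projective, and let $\fF'$ be coherent on $\fX'$. Suppose that $\fF[1/p]$ is a direct summand of $Rg_*\fF'[1/p]$. Then multiplication by some power of $p$ on $\fF$ factors through $Rg_*\fF'$. By the projection formula, the theorem for $\fF'$ implies it for $\fF$. In particular we may change $\fF$, and replace $\fX$ by a model which dominates it.

By Kodaira's lemma there are a projective birational map $\mu:S'\to S$, with $S'$ smooth, and an effective $\Q$-divisor $E$ with simple normal crossings support, such that $\lfloor E\rfloor=0$ and $\mu^*N-E$ is ample. Kawamata's covering lemma gives a finite cover $\pi:S''\to S'$, with $S''$ smooth, on which $\pi^*E$ is integral. The trace splits $\cO_{S'}\to\pi_*\cO_{S''}(\pi^*E)$. By duality, and since $R\mu_*\Omega^d_{S'}=\Omega^d_S$, the sheaf $\Omega^d_S\otimes N$ is a direct summand of the derived direct image of $\Omega^d_{S''}(\pi^*(\mu^*N-E))$. So we may assume that $N$ is ample.

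A very ample power $N^{p^a}$ defines a model of $S$ on which it extends to an ample bundle. A suitable blow-up of this model, with centre in the special fibre, dominates $\fX$ and carries line bundles $\mathfrak K$ and $\mathfrak N$ extending $\Omega^d_S$ and $N$. We take this blow-up as $\fX$, with $\fF=\mathfrak K\otimes\mathfrak N$. Twisting by the exceptional divisor, we see that $N^q$ extends to an ample bundle $\mathfrak A$ on $\fX$, for some power $q$ of $p$.

\emph{Vanishing above degree $d$.} Extend scalars to $O_{\mathbb C_p}$ and complete. Let $\nu$ be the projection from the pro-\'etale site of $S$ to $\fX$. Cohomology on $S$ is now pro-\'etale. By Zavyalov \cite[\S1.4]{Za}, the sheaves $R^j\nu_*(\hO^+/p)$ and $R^j\nu_*\hO^+$ are almost coherent, and almost zero for $j>d$.

Let $\mathcal P\subset N\otimes\fM\otimes\hO$ be the sheaf of sections whose $q$-th power lies in $\mathfrak B\otimes\hO^+$, where $\mathfrak B=\mathfrak A\otimes\fM^q$. It is an invertible $\hO^+$-module, since a local generator of $\mathfrak B$ has a $q$-th root \'etale locally on $S$. For some $c_1$ independent of $\fM$,
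\begin{equation}\label{lattice}
p^{c_1}\mathcal P\subset\mathfrak N\otimes\fM\otimes\hO^+\subset p^{-c_1}\mathcal P .
\end{equation}

Fix $j>d$ and a rational $\epsilon>0$. Each sheaf $R^i\nu_*(\hO^+/p)$ receives a map from a finitely presented sheaf with kernel and cokernel killed by an arbitrarily small power of $p$ \cite[\S1.2]{Za}. The bundle $\mathfrak B$ is ample. So Serre vanishing and the Leray spectral sequence show that $p^\epsilon$ kills $H^j(S,\mathfrak B^{Q/q}\otimes\hO^+/p)$ when $Q$ is a large power of $p$.

The $Q$-th power map is a Frobenius-semilinear isomorphism
\[
\mathcal P/p^{1/Q}\xrightarrow{\ \sim\ }\mathcal P^{\otimes Q}/p=\mathfrak B^{Q/q}\otimes\hO^+/p .
\]
Thus $p^{\epsilon/Q}$ kills $H^j(S,\mathcal P/p^{1/Q})$. As $\mathcal P/p$ is a successive extension of $Q$ copies of this sheaf, $p^\epsilon$ kills $H^j(S,\mathcal P/p)$. This holds for all $\epsilon$, so $H^j(S,\mathcal P/p^a)$ is almost zero for all $a$ and all $j>d$. The transition maps in degree $d$ are then almost surjective. Passing to the limit, $H^j(S,\mathcal P)$ is almost zero for $j>d$. By \eqref{lattice},
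\begin{equation}\label{bound}
p^{2c_1+1}H^j(\fX,\mathfrak N\otimes\fM\otimes R\nu_*\hO^+)=0\qquad(j>d).
\end{equation}

\emph{Return to coherent cohomology.} We ignore Tate twists. The Faltings extension is a class in $\mathrm{Ext}^1(\Omega^1_S\otimes\hO,\hO)$. Its $d$-th exterior power is a map $\mathfrak K[-d]\to R\nu_*\hO$, which induces an isomorphism $\mathfrak K[1/p]\simeq R^d\nu_*\hO$ \cite[\S6]{S1}. A multiple of it comes from a map $\alpha:\mathfrak K[-d]\to R\nu_*\hO^+$.

By almost coherence, the image of $R^d\nu_*\hO^+$ in $\mathfrak K[1/p]$ is bounded. Since $d$ is almost the top degree, we get a map $\beta:R\nu_*\hO^+\to\mathfrak K[-d]$ in the almost category, with $\beta\alpha=p^{c_2}$. Neither map depends on $\fM$. Tensor them with $\mathfrak N\otimes\fM$ and take $H^{d+i}$. By \eqref{bound} and flat base change, $c=2c_1+c_2+2$ works.
\end{proof}

\subsection{Approximation by classical forms}

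Let $f$ be a $\{\sigma\}$-classical eigenform of finite slope, with $\rho_f$ irreducible. By the uniqueness in Proposition \ref{crit}, its extension of finite slope to $Y_\sigma$ is an eigenform. By (E), this extension vanishes along the boundary.

Let $\mathcal L_\tau$ be the bundle of weight $2$ at $\tau$ and $0$ elsewhere, with $w=0$. On $X_\infty$ it is the pull-back of $\cO(2)$ by $z_\tau$. It is generated by
\[
s_\tau=\HT_\tau(\mathbf e_2)^2/(\mathbf e_1\wedge\mathbf e_2)\qquad\text{and}\qquad s'_\tau=s_\tau/(pz_\tau)^2 .
\]
Put $s=\prod_{\tau\ne\sigma}s_\tau$. Let $V\subset X_\infty$ be the quasi-compact open set where $|s'_\tau|\le|s_\tau|$, that is $|pz_\tau|\ge1$, for all $\tau\ne\sigma$. It lies over $Y_\sigma$ and is stable under $K_0(p)$. For $m\ge1$, let $\kappa(m)$ be the weight obtained from $\kappa$ by adding $2m$ to every $k_\tau$ with $\tau\ne\sigma$.

\begin{prop}\label{approx}
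Suppose that $k_\sigma\ge3$. There are positive integers $m_j$ divisible by $j!$, and classical cusp forms $F_j$ of weight $\kappa(m_j)$ and level $K_1(\mathfrak n)\cap K_0(p)$, such that $F_j/s^{m_j}$ tends to $f$ uniformly on $V$.
\end{prop}

\begin{proof}
Approximate the $s_\tau$ and $s'_\tau$ modulo $p$ by sections of finite level, on a finite affinoid cover. As in \cite{S2,PS2}, Raynaud's theory of formal models then gives the following data, at some fixed full level $K(p^a)$. There are a flat projective model $\fX$ of a smooth toroidal compactification $S$, and line bundles $\mathfrak L_\tau$ extending the $\mathcal L_\tau$. Each $\mathfrak L_\tau/p$ is generated by two sections $\bar s_\tau,\bar s'_\tau$ which are the reductions of $s_\tau,s'_\tau$.

In particular the $\mathfrak L_\tau$ are nef on the special fibre, hence on $S$. Put $\fM=\bigotimes_{\tau\ne\sigma}\mathfrak L_\tau$ and $\bar s=\prod_{\tau\ne\sigma}\bar s_\tau$. The formal open set $\mathfrak V=\{\bar s\ne0\}$ has the image of $V$ as its generic fibre.

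By Kodaira--Spencer, $\omega^{\kappa(1)}(-D)=\Omega^d_S\otimes N$, where $N$ is numerically equivalent to
\[
\frac{k_\sigma-2}2\,\mathcal L_\sigma+\sum_{\tau\ne\sigma}\frac{k_\tau}2\,\mathcal L_\tau .
\]
All the coefficients are positive, and $\sum_\tau\mathcal L_\tau$ is big. So $N$ is nef and big. Let $\fF$ be a $p$-torsion-free coherent model of $\omega^\kappa(-D)$. By Theorem \ref{KV}, a fixed power $p^c$ kills $H^1(\fX,\fF\otimes\fM^m)$ for all $m\ge1$.

Scale $f$ so that $f\in H^0(\mathfrak V,\fF)$. The section $\bar s^{p^j}$ has a canonical lift modulo $p^j$. So for a large multiple $m_j$ of $j!\,p^j$, the product $f\bar s^{m_j}$ extends to a global section of $\fF\otimes\fM^{m_j}/p^j$. After multiplication by $p^c$, it lifts to $H^0(\fX,\fF\otimes\fM^{m_j})$. Dividing the lift by $p^c$ gives a classical cusp form $F_j$, with $F_j/s^{m_j}-f=O(p^{j-c})$ on $V$.

Finally, for $\gamma\in K_0(p)$ the function $\gamma^*s/s$ takes values in $O_L^\times(1+p\cO^+)$ on $V$. Its $m_j$-th power tends uniformly to $1$. We may therefore replace $F_j$ by its average over the fixed finite group $K_0(p)/K(p^a)$.
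\end{proof}

\subsection{Proof of the converse}

\begin{theo}
Let $\sigma\in\Sigma_\p$, and let $f$ be a $\{\sigma\}$-classical eigenform of finite slope, with all $k_\tau\ge2$. If $k_\sigma\ge3$ or $F_\p=\Q_p$, then $\rho_f$ is $\sigma$-de Rham.
\end{theo}

\begin{proof}
Suppose that it is not. Then $\rho_f$ is irreducible, by Proposition \ref{eis}.

\emph{The case $k_\sigma\ge3$.} By \eqref{dR} we may shrink $\cU$ so that $n_\sigma\in T^\times$. Then $M(\lambda)$ contains no non-zero classical form when $\lambda_\sigma=k_\sigma$. We contradict this for $\lambda_j=\kappa(m_j)$ and $j$ large.

Recall how $M$ is constructed in \cite{AIP} and \cite[\S6]{BP}. Let $V'=\{|z_\tau|\ge R\text{ for all }\tau\}\subset V$, with $R$ large, and let $V'_0$ be its image in $X$. There is a line bundle $\omega^{\cU}$ on $V'_0\times\cU$ interpolating the $\omega^\lambda$. Over $V'\times\cU$, the Hodge--Tate trivialization identifies it with $\omega^\kappa$. At $\lambda_j$ this identification is division by $s^{m_j}$.

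Choose a finite affinoid cover of $V'_0$ on which $\omega^{\cU}(-D)$ is trivial, and let $\check C^\bullet$ be its \v Cech complex. The complex $C_{\emptyset,\cusp}\simeq M$ is a direct summand of this Banach complex. So there is a continuous $\Lambda$-linear retraction $\varepsilon:\check C^0\to M$. In weight $\lambda$, it induces the Hecke-equivariant projection of the cusp forms on $V'_0$ onto $M(\lambda)$.

Lift $f$ to $\tilde f\in M$. By Proposition \ref{approx}, $(F_j-\tilde f(\lambda_j))/s^{m_j}$ tends to $0$ uniformly on $V'$. The chosen local generators of $\omega^{\cU}$ have norms bounded above and below, by quasi-compactness. Hence $F_j-\tilde f(\lambda_j)$ is the value at $\lambda_j$ of an element of $\check C^0$ which tends to $0$. So, in a basis of $M$, the coordinates of $\varepsilon(F_j)\in M(\lambda_j)$ tend to those of $f$. Thus $\varepsilon(F_j)\ne0$ for large $j$. This form is classical, because the classical cusp forms make up a finite-dimensional Hecke-stable subspace. This is the desired contradiction.

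\emph{The case $F_\p=\Q_p$ and $k_\sigma=2$.} The set $Y_\sigma$ is now defined by conditions at the other primes above $p$. So the Iwahori--Hecke algebra of $\mathrm{GL}_2(F_\p)$ acts on $H^0(Y_\sigma,\omega^\kappa)$, and commutes with the other Hecke operators. The module $P$ generated by $f$ is a quotient of a principal series module of dimension two, on which the two slopes of $U_\p$ add up to $k_\sigma-1=1$.

By Proposition \ref{crit}, every $U_\p$-eigenvector in $P$ restricts to a non-zero overconvergent eigenform, with representation $\rho_f$. By Remark \ref{ding}, its slope is at least $1$. Hence $P$ has dimension one. It is not a twist of the Steinberg module, whose slope is $0$, so it is a twist of the trivial module. Then $f$ comes from level prime to $\p$ and is an eigenvector of the Atkin--Lehner operator at $\p$. It is therefore a multiple of its image under the degeneracy map $V_\p$, and its first Fourier coefficient vanishes. For an eigenform, this contradicts (Q).
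\end{proof}

\end{document}
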